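\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\rddown}[1]{\lfloor #1\rfloor}
\newcommand{\rdup}[1]{\lceil #1\rceil}
\newcommand{\topic}[1]{\medskip\noindent{\textbf{\sffamily #1}}}
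\newcommand{\step}[1]{\smallskip\emph{Step #1.}}

\title{Anti-pluricanonical systems and complements via successive minima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Birkar's theorems on boundedness of complements,
effective non-vanishing and effective birationality for Fano varieties.
The proof works in every dimension and covers relative complements and
generalised pairs. Effective birationality is proved first, without complements
and without adjunction on non-klt centres. A gap in the successive minima of
$-K_X$ produces a fibration, and we show that its general fibres are again
$\epsilon$-lc Fano varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Introduction}

The ground field $\Bbbk$ is algebraically closed of characteristic zero.
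Fano varieties with klt singularities are unbounded in every dimension above one.
Birkar \cite{B19} discovered that their anti-pluricanonical systems nevertheless
behave uniformly. A fixed multiple of $-K_X$ always has a member with good
singularities, and a fixed multiple defines a birational map once the
singularities of $X$ are bounded. The purpose of this paper is to reach these
results by a shorter route. The statements below are Birkar's. Our proofs quote
nothing from \cite{B19} and nothing that depends on it.

\topic{Boundedness of complements.}
For $p\in\N$ put
$$
\Phi_p=\Big\{1-\frac{j}{pl}\ \Big|\ j\in\{0,1,\dots,p\},\ l\in\N\Big\}.
$$
Generalised pairs $(X,B+\bM)$ are recalled in \ref{ss-gpairs}. Usual pairs are
the case $\bM=0$.

\begin{thm}\label{t-compl}
For all $d,p\in\N$ there is a multiple $n$ of $p$ with the following property.
Let $X\to Z$ be a contraction, let $z\in Z$, and suppose that
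\begin{itemize}
\item $(X,B+\bM)$ is a generalised lc pair over $Z$ of dimension $d$,
\item the coefficients of $B$ lie in $\Phi_p$, and $p\bM$ is b-Cartier,
\item $X$ is of Fano type over $Z$, and
\item $-(K_X+B+M_X)$ is nef over $Z$.
\end{itemize}
Then over a neighbourhood of $z$ there is $B^+\ge B$ such that $(X,B^++\bM)$
is generalised lc and $n(K_X+B^++M_X)\sim 0$.
\end{thm}

The hyperstandard set $\Phi(\mathfrak R)$ of a finite set
$\mathfrak R\subset[0,1]\cap\Q$ lies in $\Phi_p$ when $p\mathfrak R\subset\Z$.
Also, since $nB^+$ is integral and $B^+\ge B$, the inequality
$nB^+\ge n\rddown B+\rddown{(n+1)\{B\}}$ in the usual definition of a complement
holds, for $n$ and for all its multiples. So Theorem \ref{t-compl} contains the
global, relative and generalised statements \cite[Theorems 1.7, 1.8, 1.10]{B19}.
For usual pairs it was conjectured by Shokurov, who settled the case of surfaces
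\cite{Sh00}. The inductive framework is due to Prokhorov and Shokurov
\cite{PS01,PS09}.

\topic{Effective non-vanishing.}
The simplest case of the theorem is \cite[Theorem 1.1]{B19}.

\begin{cor}\label{c-nonvan}
For each $d\in\N$ there is $m\in\N$ such that every klt Fano variety $X$ of
dimension $d$ carries a divisor $M\in|-mK_X|$ with $(X,\frac1mM)$ lc.
\end{cor}

\topic{Effective birationality.}
The next statement is \cite[Theorem 1.2]{B19}. There it is the last result to be
proved, and here it is the first.

\begin{thm}\label{t-bir}
For each $d\in\N$ and $\epsilon>0$ there is $m\in\N$ such that $|-lK_X|$ defines
a birational map for every integer $l\ge m$ and every $\epsilon$-lc weak Fano
variety $X$ of dimension $d$.
\end{thm}

Birkar later gave a second proof \cite{B23}. It avoids complements in dimension
$d$, but it rests on a deeper study of adjunction on non-klt centres and on the
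boundedness of $\epsilon$-lc Fano varieties \cite{B21} in lower dimension, hence
on \cite{B19}. An independent proof for canonical singularities, by Cascini and
M$^{\rm c}$Kernan, is reported in \cite{B19}.

\topic{Comparison with earlier work.}
Theorem \ref{t-compl} has been extended to more general coefficients
\cite{HLS,Sh20,CHHX,Ch}. As far as we know these extensions all build on
\cite{B19} or \cite{B21}, so the closest proofs remain those of \cite{B19,B23}.

Our main inputs are the minimal model program, Kawamata--Viehweg vanishing, and
Theorems \ref{t-acc}, \ref{t-bnd} and \ref{t-cbf} below. All of them are also
inputs of \cite{B19}. The following parts of that paper are no longer needed:
\begin{itemize}
\item covering families of non-klt centres, adjunction on such centres, and the
lifting of sections from them (\S\S2--4);
\item the separate treatment of nearly canonical Fano varieties (\S4);
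\item Theorem 1.4 and the volume bound behind it (\S5);
\item the exceptional thresholds, volume bounds and case distinctions of \S7;
\item a second lifting argument for relative complements (\S8).
\end{itemize}
Boundedness of exceptional weak Fano varieties \cite[Theorem 1.3]{B19} follows at
once from Theorems \ref{t-compl} and \ref{t-bnd}(3). The other boundedness
statements \cite[Theorems 1.4, 1.6, 1.11]{B19} are neither used nor reproved here.

\topic{Structure of the paper.}
Section 2 fixes notation and states the results we quote. Section 3 concerns
successive minima on an arbitrary projective variety, and Section 4 proves Theorem
\ref{t-bir}. Section 5 obtains complements from a divisor or from the base of a
fibration. Section 6 treats the pairs for which no suitable divisor is available.
Section 7 assembles the proof of Theorem \ref{t-compl}.

\topic{Sketch of the proofs.}
Let $X$ be an $\epsilon$-lc Fano variety and $L=-K_X$. Impose higher and higher
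multiplicity at a general point on the members of a very ample system $|kL|$.
The base locus reaches dimension $i$ at some multiplicity $e_i$. The number $e_1$
gives an $m$ such that $|lL|$ is birational for all $l\ge m$, and we must bound
this $m$. There is an $r$ such that $e_r/e_1$ is bounded and either $r=d$ or
$e_{r+1}/e_r$ is large. The $r$-dimensional base loci are then the fibres of a
rational map $X\bir T$, and $mL$ has bounded volume on them. This part is a
finite-level version of known techniques: the differentiation method of
Ein--K\"uchle--Lazarsfeld \cite{EKL} and Nakamaye \cite{Na}, the fibrations of
Hwang--Keum \cite{HK}, and the successive minima of Ambro--Ito \cite{AI}
(see also \cite{Ba}).

Next we bound the singularities of divisors near a general fibre. As in
\cite[Proposition 4.6]{B19}, we compare with a bounded model using the negativity
lemma. This requires a bound on the total degree of the divisors with log
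discrepancy $a<1$, which is where \cite{B19} needs adjunction on non-klt centres.
Our main observation is that such a divisor occurs in the pullback of every member
of $|lL|$ with coefficient at least the fractional part $\{la\}$, and that these
fractional parts have average at least $a/2\ge\epsilon/2$. Summing over $l$ gives
the bound. If $r<d$, local vanishing then shows that $X\bir T$ is a morphism near
a general fibre. That fibre is $\epsilon$-lc Fano and induction applies.
(M$^{\rm c}$Kernan \cite{McK} obtained fibrations of this kind from families of
non-klt centres, in order to bound volumes from above.) If $r=d$, then $X$ is
bounded by a theorem of Hacon--M$^{\rm c}$Kernan--Xu.

For Theorem \ref{t-compl} we keep the plan of \cite{PS09,B19}. One lifts a
complement from a divisor, or pulls it back from the base of a fibration, or proves
that $X$ is bounded. Section 5 consists of shortened forms of arguments from
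\cite[\S\S2, 6, 8]{B19}, organised around a single consequence of ACC. Because
Theorem \ref{t-bir} is known in advance, the third alternative becomes one
proposition. It uses the averaging device of \cite[Proposition 7.13]{B19}, with a
logarithmic volume form in place of a bounded birational model.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Preliminaries}

\subsection{Divisors and pairs}
Our general reference is \cite{KM}. Varieties are quasi-projective, resolutions
are projective, and divisors have rational coefficients. A \emph{contraction} is
a projective morphism $f\colon X\to Z$ with $f_*\cO_X=\cO_Z$. We write $D\sim D'$
if $D-D'$ is principal. The space $H^0(D)$ consists of $0$ and the rational
functions $g$ with $\Div(g)+D\ge0$. Canonical divisors on birational varieties are
defined by the same rational form. We write $a(E,X,B)$ for the log discrepancy,
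and \emph{$\epsilon$-lc} means that all log discrepancies are at least $\epsilon$.
The prefix ``sub'' allows negative coefficients.

By \emph{vanishing} we mean the Kawamata--Viehweg theorem in the following form.
If $W$ is smooth, $g\colon W\to Z$ is projective, and $N$ is nef and big over $Z$
with simple normal crossing (snc) fractional part, then
$R^ig_*\cO_W(K_W+\rdup N)=0$ for $i>0$.

\subsection{Generalised pairs}\label{ss-gpairs}
Let $X$ be normal and projective over $Z$. A nef b-divisor $\bM$ is given by a
resolution $\phi\colon W\to X$ and a divisor $M_W$ which is nef over $Z$. By
pulling back and pushing down it defines a divisor $M_Y$ on each birational model
$Y$ of $X$ over $Z$. We say $p\bM$ is \emph{b-Cartier} if $pM_W$ is Cartier.
A \emph{generalised pair} $(X,B+\bM)$ consists of these data and $B\ge0$ with
$K_X+B+M_X$ $\Q$-Cartier \cite{BZ}. The \emph{crepant pullback} $B_W$ of $B$ is
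defined by
$$
K_W+B_W+M_W=\phi^*(K_X+B+M_X).
$$
We put $a(E,X,B+\bM)=1-\ord_EB_W$, taking $W$ high enough. Singularities are
defined by these numbers as usual, and we drop the word ``generalised''.

If $X$ is $\Q$-factorial, then $M_X$ is pseudo-effective over $Z$, and
$\phi^*M_X\ge M_W$ by the negativity lemma. In that case log discrepancies do not
drop if we decrease $B$ or replace $\bM$ by $t\bM$ with $0\le t\le1$.

\subsection{Varieties of Fano type}\label{ss-FT}
We say $X$ is \emph{of Fano type} over $Z$ if $(X,\Gamma_0)$ is klt and
$-(K_X+\Gamma_0)$ is ample over $Z$ for some $\Gamma_0$. Nef and big in place of
ample gives the same notion. By \cite{BCHM}, such an $X$ has a small
$\Q$-factorialisation, on which every divisor has a terminating MMP over $Z$.
All the resulting models are of Fano type over $Z$, and their relatively nef
divisors are relatively semi-ample. The image of a projective variety of Fano type
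under a contraction is of Fano type \cite[Lemma 2.8]{PS09}.

\subsection{Quoted results}
A set of projective varieties, or of varieties with a reduced divisor, is
\emph{bounded} if its members occur as fibres of one projective family of finite
type. A set of pairs $(X,\Delta)$ is \emph{log birationally bounded} if there are
birational maps $Y\bir X$, with $(Y,\Sigma)$ in a bounded set, such that $\Sigma$
contains the exceptional divisors of the map and the transform of $\Supp\Delta$.

\begin{thm}[{\cite[Theorems 1.5, 1.6]{BZ}}]\label{t-acc}
Fix $d$ and a DCC set $I\subset[0,\infty)$. Consider $X$ of dimension at most
$d$, a divisor $B$ with coefficients in $I$, and $\bM=\mu\bN$ with $\mu\in I$ and
$\bN$ nef and b-Cartier.
\begin{enumerate}
\item For $X$ $\Q$-factorial klt, the thresholds
$\sup\{t\mid (X,tB+t\bM)\text{ is lc}\}$ satisfy the ACC.
\item If $(X,B+\bM)$ is projective lc and $K_X+B+M_X\equiv0$, then the
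coefficients of $B$ lie in a finite set depending only on $d,I$. So does $\mu$,
unless $\bN\equiv0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{t-bnd}
All varieties in this statement are normal and projective of dimension $d$.
\begin{enumerate}
\item \cite[Lemma 3.2]{HMX13} If $|A|$ is base point free and birational on $W$,
$A'=(4d+2)A$, and $\Sigma$ is reduced, then
$\Sigma\cdot A'^{d-1}\le2^d\vol(K_W+\Sigma+A')$.
\item \cite[Theorem 1.6]{HMX14} Fix $\epsilon,c>0$. A log birationally bounded
set of $\epsilon$-lc pairs $(X,\Delta)$, with $K_X+\Delta$ ample and non-zero
coefficients at least $c$, is bounded.
\item \cite[Theorem 1.3]{HX} The klt pairs $(X,C)$ with $C$ big,
$K_X+C\sim_\Q0$, and coefficients in a fixed finite set of rational numbers form
a bounded set.
\end{enumerate}
\end{thm}

Let $f\colon X\to V$ be a contraction, and let $E$ and $Q$ be prime divisors over
$X$ and $V$. We say $E$ \emph{dominates} $Q$ if $\ord_E$ restricts to a positive
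multiple of $\ord_Q$ on $\Bbbk(V)$. This multiple is denoted $\ord_EQ$. Every $E$
whose centre does not map onto $V$ dominates some $Q$. The next result is the
canonical bundle formula of Kawamata and Ambro, in its lc form.

\begin{thm}[{\cite[Theorem 3.6]{FG}}]\label{t-cbf}
Let $(X,B)$ be a projective lc pair and $f\colon X\to V$ a contraction with
$K_X+B\sim_\Q f^*D$. For $Q$ over $V$ let $t_Q$ be the minimum of
$a(E,X,B)/\ord_EQ$ over all $E$ dominating $Q$. For a resolution
$\psi\colon V'\to V$ put
$$
J_{V'}=\psi^*D-K_{V'}-\sum_{Q\subset V'}(1-t_Q)Q.
$$
If $V'$ is high enough, then $J_{V'}$ is nef and its pullback to any higher
resolution $V''$ is $J_{V''}$.
\end{thm}

\subsection{Resolutions in bounded families}

\begin{lem}\label{l-res}
For $r,v\in\N$ there is $b\in\N$ with the following property. Let
$K\supseteq\Bbbk$ be a field, $Y\subseteq\PP^n_K$ a geometrically integral closed
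subvariety of dimension $r$, and $Y'\subset Y$ a reduced closed subset, empty or
of pure dimension $r-1$. Suppose both have degree at most $v$. Then there are
\begin{itemize}
\item a resolution $\nu\colon\overline Y\to Y$,
\item a reduced snc divisor $\overline\Sigma$ containing $\nu^{-1}(Y')$ and all
divisors contracted by $\nu$, and
\item a very ample $\overline H$ such that $\nu^*\cO(b)(-\overline H)$ has a
non-zero section.
\end{itemize}
For $K=\Bbbk$ we can take $(\overline Y,\overline\Sigma)$ in a bounded set.
\end{lem}
\begin{proof}
Passing to the linear span of $Y$ gives $n<r+v$. So the $(Y,Y')$ are $K$-points
of a fixed subscheme of finite type in a product of Hilbert schemes over $\Bbbk$.
Make the required choices at the generic point of a component, where $b$ exists
because $\nu^*\cO(1)$ is big. They spread out over an open set, and noetherian
induction finishes the proof.
\end{proof}

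The next lemma is a numerical substitute for boundedness of Cartier indices in
families (cf.\ \cite[Lemma 2.24]{B19}, \cite{HJ}).

\begin{lem}\label{l-denom}
For a bounded set of normal projective varieties there is $q\in\N$ such that
$q\phi^*D$ is Cartier for every member $X$, every integral $\Q$-Cartier divisor
$D$ on $X$, and every sufficiently high resolution $\phi\colon W\to X$.
\end{lem}
\begin{proof}
One resolution for each $X$ is enough. Let $E_j$ be its exceptional divisors,
$d=\dim X$ and $c_j=\dim\phi(E_j)$. Take very ample divisors $H$ on $X$ and $H'$
on $W$, and put
$$
C_j=E_j\cdot(\phi^*H)^{c_j}\cdot H'^{\,d-2-c_j}.
$$
This class is represented by a curve contracted by $\phi$. Making the choices in
families, we can assume that only finitely many matrices $(E_i\cdot C_j)$ occur.

We have $E_i\cdot C_j=0$ if $c_i<c_j$, so the matrix is block triangular. The
diagonal block with $c_i=c_j=c$ is computed on the smooth surface cut out by $c$
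general members of $\phi^*|H|$ and $d-2-c$ general members of $|H'|$. It is the
intersection matrix of non-zero effective curves, without common components,
which are contracted by a birational morphism. Hence it is negative definite, and
the whole matrix is invertible. Write $\phi^*D=\widetilde D+\sum x_iE_i$ with
$\widetilde D$ the birational transform. Then
$\sum x_iE_i\cdot C_j=-\widetilde D\cdot C_j\in\Z$ for all $j$, and Cramer's rule
bounds the denominators of the $x_i$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Successive minima}

\subsection{The numbers $e_i$}\label{ss-minima}
Let $X$ be a normal projective variety of dimension $d$, and $H$ a very ample
divisor with $h^0(H)\ge H^d/(2\cdot d!)$. For a smooth closed point $x$ and an
integer $j\ge0$ put
$$
V_x(j)=\{s\in H^0(X,\cO_X(H))\mid \mult_xs>j\},
$$
and let $\Bs_x(j)\subseteq X$ be the common zero set of these sections. Thus
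$\Bs_x(0)=\{x\}$, and $\Bs_x(j)=X$ for $j\ge H^d$. As only finitely many $j$
matter, there is a smooth dense open set $U\subseteq X$ such that for every $j$:
\begin{itemize}
\item the $V_x(j)$ form a vector bundle over $U$, so that
$\Bs(j)=\{(x,y)\mid y\in\Bs_x(j)\}$ is closed in $U\times X$;
\item the local dimension $\dim_x\Bs_x(j)$ is the same for all $x\in U$;
\item each irreducible component of $\Bs(j)\cap(U\times U)$ dominates the second
factor.
\end{itemize}
The last condition is achieved by removing from $U$ the closures of the images of
the other components. For $x\in U$ and $1\le i\le d$ define
$$
e_i=\min\{j\mid\dim_x\Bs_x(j)\ge i\}.
$$
Then $1\le e_1\le\dots\le e_d$, and we put $e_{d+1}=\infty$. These are
finite-level forms of the successive minima of \cite{AI}, numbered in the opposite
order. The basic tool is the differentiation argument of \cite{EKL}.

\begin{lem}\label{l-diff}
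If $x,y\in U$ and $y\in\Bs_x(j)$, then $\mult_ys\ge\mult_xs-j$ for every section
$s$ of $\cO_X(H)$.
\end{lem}
\begin{proof}
We can assume $s\ne0$ and $\mu:=\mult_xs>j$. Extend $s$ to a section $\sigma$ of
the bundle with fibres $V_{x'}(\mu-1)$, over a neighbourhood $U'$ of $x$ with
\'etale coordinates. As a section of the pullback of $\cO_X(H)$ to $U'\times X$,
it vanishes to order at least $\mu$ along the diagonal. A derivative of $\sigma$
of order less than $\mu-j$ in the first variable therefore takes values in the
spaces $V_{x'}(j)$, so it vanishes on $\Bs(j)$.

Let $R$ be a component of $\Bs(j)\cap(U'\times U)$ through $(x,y)$, and let
$(x',y')\in R$ be general. We have shown that $\sigma|_{U'\times\{y'\}}$ has
multiplicity at least $\mu-j$ at $(x',y')$. The second projection is smooth on $R$
at this point, so the tangent space of $U'\times\{y'\}$ maps onto the normal space
of $R$. The leading form of $\sigma$ along $R$ thus restricts to a non-zero form,
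and $\mult_R\sigma\ge\mu-j$. By semi-continuity $\mult_{(x,y)}\sigma\ge\mu-j$.
Now restrict to $\{x\}\times X$.
\end{proof}

\subsection{Consequences of a gap}
For the rest of this section fix $1\le r\le d$ with $e_{r+1}>2e_r$. Let
$\mathcal G$ be the set of $r$-dimensional closed subvarieties $G$ such that
$x\in G\subseteq\Bs_x(e_r)$ for some $x\in U$. They cover $U$.

\begin{lem}\label{l-degree}
Every $G\in\mathcal G$ satisfies $H^r\cdot G\le4^dd!\,e_r^r$.
\end{lem}
\begin{proof}
Take $x\in U$ with $x\in G\subseteq\Bs_x(e_r)$. We first bound $H^d$, following
\cite{AI}. The tangent cone of $\Bs_x(e_i)$ at $x$ has dimension at least $i$. So
we can choose successively a basis $u_1,\dots,u_d$ of $T_xX$ with $u_i$ in the
$i$-th cone. Let $z_1,\dots,z_d$ be the dual coordinates. Suppose $s$ has
multiplicity $\mu$ at $x$ and leading form $\bar s$. By Lemma \ref{l-diff}, its
derivatives of order less than $\mu-e_i$ vanish on $\Bs_x(e_i)$ near $x$. Hence
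those of $\bar s$ vanish at $u_i$, which means that $\bar s$ has degree at most
$e_i$ in $z_i$. Counting monomials gives $h^0(H)\le\prod(e_i+1)$, and so
$$
H^d\le2^{d+1}d!\,e_1\cdots e_d.
$$

Now define effective cycles $Y_d=X,Y_{d-1},\dots,Y_r$, with $\dim Y_i=i$, all of
whose components contain $G$. Given $Y_i$ with $i>r$, let $D_i$ be the divisor of
a general element of $V_x(e_i-1)$. It contains no component of $Y_i$, since
$\dim_x\Bs_x(e_i-1)<i$. Also $\mult_GD_i\ge e_i-e_r\ge e_i/2$ by Lemma
\ref{l-diff}. Let $Y_{i-1}$ be the part of $Y_i\cdot D_i$ whose components contain
$G$. Its $H$-degree is at most that of $Y_i$, and
$\mult_GY_{i-1}\ge\mult_GY_i\cdot\mult_GD_i$ by \cite[\S12.4]{Fu}. As $Y_r$ is a
multiple of $G$, we get
$$
2^{r-d}e_{r+1}\cdots e_d\,(H^r\cdot G)\le H^d.
$$
The two displayed inequalities give the lemma.
\end{proof}

\begin{lem}\label{l-fibration}
There are a resolution $\phi\colon W\to X$ and a contraction $f\colon W\to T$
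onto a smooth projective variety such that $\phi$ maps a general fibre of $f$
birationally onto a member of $\mathcal G$.
\end{lem}
\begin{proof}
Write $e=e_r$. Take $G\in\mathcal G$ and $x\in U$ with
$x\in G\subseteq\Bs_x(e)$. Since $2e<e_{r+1}$, the variety $G$ is a component of
$\Bs_x(2e)$. Let $G^\circ$ be the set of points of $G\cap U$ lying on no other
component. For $y\in G^\circ$, Lemma \ref{l-diff} gives $V_x(2e)\subseteq V_y(e)$,
so $\Bs_y(e)\subseteq\Bs_x(2e)$. As $\dim_y\Bs_y(e)\ge r$, we conclude that
\begin{equation}\label{e-unique}
G\text{ is the only component of }\Bs_y(e)\text{ through }y,
\text{ for every }y\in G^\circ.
\end{equation}
Since $\Bs(e)$ is closed, $G\subseteq\Bs_y(e)$ for all $y\in G\cap U$.

The members of $\mathcal G$ have bounded degree and cover $U$. So there is a
locally closed subvariety $T'$ of the Hilbert scheme of $X$, parametrising
varieties $G_t$, in which the members of $\mathcal G$ are dense, and whose
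universal family $\mathcal F$ dominates $X$. By flatness and the closedness of
$\Bs(e)$, we have $G_t\subseteq\Bs_y(e)$ for all $t\in T'$ and $y\in G_t\cap U$.
In particular a general $G_t$ is in $\mathcal G$. By \eqref{e-unique}, the fibre
of $\mathcal F\to X$ over any point of $G_t^\circ$ is a single point. These points
are dense in $X$, so $\mathcal F\to X$ is birational. It remains to compactify
and resolve $\mathcal F\to T'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Effective birationality}

In this section $\phi\colon W\to X$ is a resolution of a projective klt variety,
$\Lambda$ is defined by $K_W+\Lambda=\phi^*K_X$, and $f\colon W\to T$ is a
contraction onto a smooth variety. The fibre over a closed point $w$ is $F_w$.

\subsection{Singularities near fibres of bounded volume}

\begin{prop}\label{p-sing}
For $d,v\in\N$ and rational $\epsilon\in(0,1)$ there is $c>0$, with $1/c\in\N$,
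having the following property. Suppose that
\begin{itemize}
\item $X$ is an $\epsilon$-lc Fano variety of dimension $d$, and $L=-K_X$,
\item $m\ge1/c$ is an integer, and $|lL|$ is birational for all integers $l\ge m$,
\item a general fibre $F$ of $f$ has dimension $r\ge1$, and
$(m\phi^*L)^r\cdot F\le v$.
\end{itemize}
Then there is a dense open set $T^\circ\subseteq T$ such that
$(W,\Lambda+\phi^*D)$ is sub-$\frac\epsilon2$-lc near $F_w$ whenever
$0\le D\sim_\Q cmL$, $w\in T^\circ$ and $F_w\not\subseteq\Supp\phi^*D$.
\end{prop}
\begin{proof}
We are free to replace $W$ by a higher resolution. So we can assume that the
movable part $A$ of $|\rddown{m\phi^*L}|$ is base point free. It defines a
birational morphism, and $A\le m\phi^*L$. Let $\Sigma$ be the reduced sum of the
components of $\Lambda$ with positive coefficient.

\step1 We bound the degree of $\Sigma$. For $a\in(0,1)$ and $N\in\N$ the
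fractional parts $\{la\}$ satisfy
\begin{equation}\label{e-frac}
\sum_{l=1}^N\{la\}\ge\frac{Na}2.
\end{equation}
Indeed, each term arises from the previous one either by adding $a$ or by
subtracting $1-a$. Cut the sequence before each addition. Every piece is an
arithmetic progression with first term at least $a$ and last term at least $0$,
so its average is at least $a/2$.

Put $h=\rdup{4/\epsilon}$ and choose $D_l\in|lL|$ for $m<l\le hm$. Let $E$ be a
component of $\Sigma$, so that $a=a(E,X,0)\in[\epsilon,1)$. The divisor
$\phi^*D_l\sim-lK_W-l\Lambda$ is effective, and its coefficient along $E$ is
congruent to $la$ modulo $\Z$. That coefficient is therefore at least $\{la\}$.
By \eqref{e-frac}, the sum of $\{la\}$ over $m<l\le hm$ is at least
$hm\epsilon/2-m\ge m$. Thus $m\Sigma\le\sum\phi^*D_l$. As $A$ and $\phi^*L$ are
nef,
$$
\Sigma\cdot A^{r-1}\cdot F\le h^2(m\phi^*L)\cdot A^{r-1}\cdot F\le h^2v.
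$$

\step2 We construct a bounded model over $T$. The system $|A|$ maps the generic
fibre of $f$ birationally onto a variety $Y\subseteq\PP^n_{\Bbbk(T)}$ of degree at
most $v$. The $(r-1)$-dimensional part $Y'$ of the image of $\Sigma$ has degree at
most $h^2v$. Apply Lemma \ref{l-res}, with a number $b$ that works for all
$r\le d$, and choose $c$ with $cb^{d-1}v\le\epsilon/2$.

Spread the result out to a smooth projective morphism $\overline W\to T^\circ$
with an snc divisor $\overline\Sigma$ and a relatively very ample divisor
$\overline H$. A horizontal prime divisor on $\overline W$ outside
$\overline\Sigma$ gives a divisor on the normalisation of $Y$. So it appears on
$W$, and it is not a component of $\Sigma$. Its log discrepancy with respect to
$X$ is therefore at least $1$.

Now replace $W$ by a higher resolution and shrink $T^\circ$. Working over
$T^\circ$, we can assume that $f$ is smooth, that $\Lambda$ has no vertical
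component, and that there is a birational morphism $g\colon W\to\overline W$ which
is an isomorphism at the generic point of every fibre. Since $X$ is $\epsilon$-lc,
$$
g_*\Lambda\le(1-\epsilon)\overline\Sigma.
$$

\step3 We compare singularities. Let $D,w$ be as in the statement and put
$\overline D=g_*\phi^*D$. This divisor does not contain the fibre
$\overline W_w$. The $\overline H$-degree of its restriction to that fibre is
$$
\phi^*D\cdot(g^*\overline H)^{r-1}\cdot F
\le b^{r-1}\phi^*D\cdot A^{r-1}\cdot F\le cb^{r-1}v\le\epsilon/2.
$$
So $\frac2\epsilon\overline D$ has multiplicity at most $1$ at every point of
$\overline W_w$, and $(\overline W,\frac2\epsilon\overline D)$ is lc near
$\overline W_w$. The pair $(\overline W,\overline\Sigma)$ is lc and
$(\overline W,0)$ is $1$-lc. Averaging these three pairs with weights
$\frac\epsilon2,1-\epsilon,\frac\epsilon2$ shows that
$(\overline W,(1-\epsilon)\overline\Sigma+\overline D)$ is $\frac\epsilon2$-lc
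near $\overline W_w$. Finally, $K_W+\Lambda+\phi^*D\sim_\Q(cm-1)\phi^*L$ is nef.
The negativity lemma gives
$$
K_W+\Lambda+\phi^*D\le
g^*\big(K_{\overline W}+(1-\epsilon)\overline\Sigma+\overline D\big),
$$
and the claim follows.
\end{proof}

\subsection{Regularity near a fibre}
The next lemma is a first order version of the connectedness principle.

\begin{lem}\label{l-regular}
Suppose $\dim T>0$, $f$ is smooth over $t\in T$, and
$F_t\not\subseteq\Supp\Lambda$. Let $\mathcal D$ be a linear system of Cartier
divisors on $X$ and $\tau>0$ a rational number such that
\begin{itemize}
\item $\tau\mult_{F_t}\phi^*D\ge\dim T+1$ for all $D\in\mathcal D$, and
\item for every $w\ne t$ in a neighbourhood of $t$ there is $D\in\mathcal D$ with
$(W,\Lambda+\tau\phi^*D)$ sub-klt near $F_w$.
\end{itemize}
Then the rational map $X\bir T$ is a morphism near $\phi(F_t)$.
\end{lem}
\begin{proof}
Take $\pi\colon W'\to W$ dominating the blowup of $F_t$ such that
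$\psi=\phi\pi$ is a log resolution of $X$ and $\mathcal D$. Let $R$ be the fixed
part of $\psi^*\mathcal D$. Inside the sheaf of rational functions put
$$
\mathcal J=\pi_*\cO_{W'}(\rdup{K_{W'}-\psi^*K_X-\tau R}),\qquad
\mathcal I=\mathcal J\cap\cO_W.
$$
As $-R$ is nef over $X$, vanishing and the Leray sequence give
$R^1\phi_*\mathcal J=0$. Sections of $\mathcal J+\cO_W$ have poles only along
$\phi$-exceptional divisors, so $\phi_*(\mathcal J+\cO_W)=\cO_X$. Since
$(\mathcal J+\cO_W)/\mathcal J=\cO_W/\mathcal I$, the map
$$
\cO_X\longrightarrow\phi_*(\cO_W/\mathcal I)
$$
is surjective.

Let $\mathfrak a$ be the ideal of $F_t$. The first hypothesis gives
$\mathcal I\subseteq\mathfrak a^2$ at the generic point of $F_t$, hence everywhere
because $F_t$ is smooth. The second gives $\mathcal I=\cO_W$ near $F_w$ for
$w\ne t$ close to $t$. Thus $F_t$ is a connected component of the support of
$\cO_W/\mathcal I$.

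Let $y\in\phi(F_t)$ and let $u_i$ be regular parameters of $T$ at $t$. Each
$f^*u_i$ defines a section of $\cO_W/\mathcal I$ along $F_t$, which we extend by
zero on the other components. Lift it to $g_i\in\cO_{X,y}$. Near
$F_t\cap\phi^{-1}(y)$ we have $\phi^*g_i\equiv f^*u_i$ modulo $\mathfrak a^2$, so
there the $\phi^*g_i$ generate $\mathfrak a$ by Nakayama's lemma. In particular
$g_i(y)=0$, and so the $\phi^*g_i$ vanish on all of $\phi^{-1}(y)$. It follows
that $F_t\cap\phi^{-1}(y)$ is open and closed in the connected set
$\phi^{-1}(y)$. Hence $f$ maps $\phi^{-1}(y)$ to the point $t$. As $X$ is normal,
$X\bir T$ is defined at $y$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{t-bir}]
We can assume that $\epsilon\in(0,1)$ is rational and that the theorem holds in
all smaller positive dimensions. Passing to the anti-canonical model, we can
assume that $L=-K_X$ is ample. Choose $k\in\N$, depending on $X$, such that $H=kL$
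satisfies the conditions of \ref{ss-minima}. Put
$$
m=\rdup{2dk/e_1}.
$$

\step1 We show that $|lL|$ is birational for $l\ge m$. A point $x\in U$ is
isolated in $\Bs_x(e_1-1)$, so $H\cdot C\ge e_1\mult_xC$ for every curve $C$. Take
distinct $x,y\in U$. Let $\psi\colon X'\to X$ be a log resolution which over $U$
is the blowup of $x$ and $y$, with exceptional divisors $E_x,E_y$. Then
$\psi^*H-e_1E_x$ and $\psi^*H-e_1E_y$ are nef. Since $(l+1)e_1/k>2d$, the divisor
$(l+1)\psi^*L-dE_x-dE_y$ is nef and big. By vanishing, the sections of
$K_X+(l+1)L=lL$ separate $x$ and $y$.

It remains to bound $m$ in terms of $d,\epsilon$. We can assume $m\ge2$, so that
$m\le4dk/e_1$.

\step2 We locate a gap. Starting from $\lambda_1=1$, define
$$
v_i=4^dd!\,(4d\lambda_i)^i,\qquad \lambda_{i+1}=2\lambda_i+1/c_i,
$$
where $c_i$ is given by Proposition \ref{p-sing} for $d,v_i,\epsilon$. These
numbers depend only on $d,\epsilon$. Let $r\le d$ be the largest index with
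$e_r\le\lambda_re_1$, and write $c=c_r$, $v=v_r$. Then
\begin{equation}\label{e-gap}
e_{r+1}>2e_r+e_1/c.
\end{equation}
Take $\phi$ and $f$ from Lemma \ref{l-fibration}. By Lemma \ref{l-degree}, a
general fibre $F$ satisfies
$$
(m\phi^*L)^r\cdot F\le(4d/e_1)^r\,4^dd!\,e_r^r\le v.
$$
We can assume $m>1/c$, so Proposition \ref{p-sing} applies.

\step3 Suppose $r<d$. Let $t\in T^\circ$ be general and $G=\phi(F_t)$. Choose
$x\in U$ with $x\in G\subseteq\Bs_x(e_r)$. Let $\mathcal D\subseteq|H|$ be the
system given by $V_x(e_{r+1}-1)$, and let $\tau=cm/k$. For $D\in\mathcal D$, Lemma
\ref{l-diff} and \eqref{e-gap} give
$$
\tau\mult_GD\ge\tau(e_{r+1}-e_r)\ge me_1/k\ge2d.
$$
The base locus of $\mathcal D$ has dimension $r$ at $x$, so $G$ is one of its
components. Near a general point of $F_t$ the inverse image of the base locus is
therefore $F_t$. As $f$ is open there, no other fibre near $F_t$ is mapped into
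the base locus. Since $\tau D\sim_\Q cmL$, Proposition \ref{p-sing} supplies the
second hypothesis of Lemma \ref{l-regular}. So $X\bir T$ is a morphism near $G$.

The inverse image in $W$ of the indeterminacy locus is thus disjoint from $F_t$.
Hence an open subset of $X$ is projective over an open subset of $T$. A general
fibre $G'$ of this morphism is $\epsilon$-lc with $-K_{G'}=L|_{G'}$, so it is
Fano. By induction $|-m'K_{G'}|$ is birational for some $m'$ depending only on
$r,\epsilon$. Then $(m'L)^r\cdot G'\ge1$, while $(mL)^r\cdot G'\le v$. This
bounds $m$.

\step4 Suppose $r=d$, so that $T$ is a point. Take $M\in|mL|$. By Proposition
\ref{p-sing} the pair $(X,cM)$ is $\frac\epsilon2$-lc, and $K_X+cM$ is ample.
We can assume that the movable part $A$ of $|\rddown{m\phi^*L}|$ is base point
free. Let $\Sigma'$ be the reduced sum of the $\phi$-exceptional divisors and the
transform of $\Supp M$. Pushing sections down to $X$ gives
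$$
\vol(K_W+\Sigma'+(4d+2)A)\le\vol((4d+3)M)\le(4d+3)^dv.
$$
By Theorem \ref{t-bnd}(1), $\Sigma'\cdot A^{d-1}$ is bounded, and $A^d\le v$.
Lemma \ref{l-res}, applied to the image of $(W,\Sigma')$ under $|A|$, shows that
the pairs $(X,cM)$ are log birationally bounded. By Theorem \ref{t-bnd}(2) the
varieties $X$ are bounded. Lemma \ref{l-denom} gives $q$ depending only on
$d,\epsilon$ with $(qL)^d\ge1$. Therefore $m^d\le q^dv$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Complements from lower dimension}

\subsection{General remarks}\label{ss-remarks}
Let $X\to Z$ be a contraction with $X$ $\Q$-factorial and of Fano type over $Z$,
and let $z\in Z$ be a closed point. We take $Z$ affine, possibly a point, and
shrink it around $z$ without comment. Positivity is understood over $Z$. We write
$\Gamma_0$ for a boundary as in \ref{ss-FT}. Adding a general ample divisor to it
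gives a big boundary $\Omega_0$ with $(X,\Omega_0)$ klt and $K_X+\Omega_0\sim_\Q0$.

For a pair $(X,B+\bM)$ put $P=-(K_X+B+M_X)$. A \emph{$\Q$-complement} is a divisor
$\Omega\ge B$ with $(X,\Omega+\bM)$ lc and $K_X+\Omega+M_X\sim_\Q0$. It is an
\emph{$n$-complement} if $n(K_X+\Omega+M_X)\sim0$. A \emph{bounded complement} is
an $n$-complement with $n$ depending only on the numbers fixed in the statement at
hand. We use four standard facts.

(1) If the pair is lc and $P$ is nef, then $P$ is semi-ample, so a
$\Q$-complement exists.

(2) Complements push down under birational contractions, and their log
discrepancies do not change. Conversely, let $X\bir X'$ be a sequence of MMP steps
which are $P$-negative or $P$-trivial. The log discrepancies of $(X,B+\bM)$ do not
increase. So the crepant pullback of an $n$-complement on $X'$ is an
$n$-complement on $X$. If a $\Q$-complement exists, then an MMP on $P$ ends with
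an lc pair on which $P$ is nef. It contracts no component of $\rddown B$, as the
log discrepancy of that component would become negative. We call this
\emph{making $P$ nef}.

(3) Suppose $(X,B+\bM)$ is klt and $P$ is ample. Then there is $\Gamma\ge B$ with
$(X,\Gamma)$ klt, $-(K_X+\Gamma)$ ample, and $a(E,X,\Gamma)\le a(E,X,B+\bM)$ for
all $E$. Indeed, on a high log resolution $M_W+\frac12\phi^*P$ is nef and big. So
it is $\Q$-linearly equivalent to some $G\ge0$ with $(W,B_W+G)$ sub-klt, and we
take $\Gamma=B+\phi_*G$.

(4) Let $\Omega$ be a $\Q$-complement. Any finite set of exceptional divisors with
$a(E,X,\Omega+\bM)<1$ is the set of exceptional divisors of a birational
contraction $Y\to X$ with $Y$ $\Q$-factorial and of Fano type. To see this, apply
(3) to $(X,s\Omega+(1-s)\Gamma_0+s\bM)$ with $s<1$ close to $1$, and then use
\cite[Corollary 1.4.3]{BCHM}.

\subsection{Rounding up}
The following lemma is our only use of ACC. For statements of this type see
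\cite{PS09}, the end of \cite[\S2]{B19}, and \cite{HLS}.

\begin{lem}\label{l-round}
For $d,p\in\N$ there is a rational $\delta=\delta(d,p)\in(0,1)$ with the following
property. In the setting of \ref{ss-remarks}, suppose that
\begin{itemize}
\item $\dim X=d$, the coefficients of $B$ lie in $\Phi_p$, and $p\bM$ is b-Cartier,
\item $(X,(1-\delta)B+t\bM)$ has a $\Q$-complement for some rational
$t\in[1-\delta,1]$.
\end{itemize}
Then $(X,B+\bM)$ has a $\Q$-complement.
\end{lem}
\begin{proof}
Otherwise there are counterexamples $(X_i,B_i+\bM_i)$ with $s_i=1-\delta_i$
tending to $1$. By \ref{ss-remarks}(2) they remain counterexamples after an MMP on
$P_i$. The pair $(X_i,s_iB_i+s_i\bM_i)$ is lc, and
$-(K_{X_i}+s_iB_i+s_iM_{X_i})$ is pseudo-effective. By Theorem \ref{t-acc}(1),
$(X_i,B_i+\bM_i)$ is lc for large $i$. Then $P_i$ is not nef, by
\ref{ss-remarks}(1). So the MMP has ended with a Mori fibre space on which $-P_i$
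is relatively ample.

On a general fibre we get $K_{X_i}+u_i(B_i+M_{X_i})\equiv0$ for some
$u_i\in[s_i,1)$, and $B_i+M_{X_i}$ is not numerically trivial there. Passing to a
subsequence, the $u_i$ strictly increase, so $\bigcup u_i\Phi_p$ satisfies the
DCC. Note that $1/p\in\Phi_p$. By Theorem \ref{t-acc}(2) there are non-zero
$b_i\in\Phi_p$ such that the $u_ib_i$ lie in a finite set. This is impossible,
because the $b_i$ have a non-decreasing subsequence.
\end{proof}

\subsection{Weakly $\delta$-exceptional pairs}
Let $\cC(d,p)$ be the class of $d$-dimensional pairs $(X,B+\bM)$ as in
\ref{ss-remarks} such that $pB$ is integral, $p\bM$ is b-Cartier, and a
$\Q$-complement exists. Put $\delta=\delta(d,p)$. We call a member
\emph{weakly $\delta$-exceptional} if $(X,\Delta+t\bM)$ is lc over a neighbourhood
of $z$ whenever
\begin{equation}\label{e-weak}
t\in[1-\delta,1]\cap\Q,\qquad\Delta\ge tB,\qquad K_X+\Delta+tM_X\sim_\Q0.
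\end{equation}
\emph{In the rest of this section and in Section 6 we assume Theorem
\ref{t-compl} in dimension less than $d$.}

\subsection{Lifting complements from a divisor}
The method goes back to Shokurov; compare \cite{PS01} and
\cite[Propositions 6.7, 6.8]{B19}.

\begin{prop}\label{p-plt}
Let $(X,B+\bM)\in\cC(d,p)$ with $P$ nef. Suppose there is a boundary $\Gamma$
such that
\begin{itemize}
\item $(X,\Gamma)$ is plt and $-(K_X+\Gamma)$ is ample, and
\item $S=\rddown\Gamma$ is a prime component of $\rddown B$ which meets the fibre
over $z$.
\end{itemize}
Then $(X,B+\bM)$ has a bounded complement.
\end{prop}
\begin{proof}
Let $\phi\colon W\to X$ be a high log resolution of all the divisors involved.
Let $S_W$ be the transform of $S$, and write $K_W+\Gamma_W=\phi^*(K_X+\Gamma)$.
The coefficients of $\Gamma_W-S_W$ are less than $1$. The variety $S$ is normal.

\step1 Let $D$ be a nef integral divisor whose support does not contain $S$. We
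claim that $H^0(D)\to H^0(D|_S)$ is surjective. Put
$N=\rdup{\phi^*D-\Gamma_W}+S_W$. Then
$$
N-S_W=K_W+\rdup{\phi^*(D-K_X-\Gamma)},
$$
so $H^0(N)\to H^0(N|_{S_W})$ is surjective by vanishing. The claim follows because
$\phi_*N=D$ and $N|_{S_W}\ge\rddown{\phi^*D|_{S_W}}$.

The case $D=0$ shows that the map from $S$ to its image in $Z$ is a contraction.
Restricting $K_X+\Gamma$ shows that $S$ is of Fano type over this image.

\step2 We apply induction on $S$. Changing $K_X$ and $p\bM$ by principal divisors,
we can assume that $S$ is a component of neither $K_X+S$ nor $M_X$. Let $B_S$ be
the pushdown of $(B_W-S_W)|_{S_W}$, and let $\bN$ be given by $M_W|_{S_W}$. Then
$(S,B_S+\bN)$ is lc, $p\bN$ is b-Cartier, $K_S+B_S+N_S=-P|_S$, and
$$
B_S=\Diff_S(0)+(B-S)|_S+\phi_*\big((\phi^*M_X-M_W)|_{S_W}\big).
$$
Let $Q$ be a prime divisor on $S$. As $(X,S)$ is plt, there is $l\in\N$ such that
$\Diff_S(0)$ has coefficient $1-\frac1l$ along $Q$, and $l$ times any integral
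divisor on $X$ is Cartier at the generic point of $Q$
\cite[Proposition 3.9]{Sh92}. The other two terms are effective, and their
coefficients along $Q$ lie in $\frac1{pl}\Z$. So the coefficients of $B_S$ lie in
$\Phi_p$.

By induction there is an $n$-complement $B_S+R_S$, with $n$ bounded and divisible
by $p$. Step 1 with $D=nP$ gives $R\ge0$ with $nR\sim nP$ and $R|_S=R_S$. Put
$B^+=B+R$.

\step3 It remains to show that $(X,B^++\bM)$ is lc over $z$. Suppose not. Let
$B_W^+$ be the crepant pullback and put $\Theta=(1-\eta)B_W^++\eta\Gamma_W$ with
$\eta>0$ small. Write $\rddown\Theta=S_W+S'-E$, where $S_W,S',E$ are effective
without common components. Then $E$ is $\phi$-exceptional and $S'$ meets the fibre
over $z$. Since $(S,B_S+R_S+\bN)$ is lc, the coefficients of
$(\Theta-S_W)|_{S_W}$ are less than $1$. So $S'$ is disjoint from $S_W$.

The divisor $-(K_W+\Theta)\sim_\Q(1-\eta)M_W-\eta\phi^*(K_X+\Gamma)$ is nef and
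big. By vanishing, the map
$$
H^0(\cO_Z)=H^0(E)\longrightarrow H^0(\cO_{S_W}(E))\oplus H^0(\cO_{S'}(E))
$$
is surjective. A lift of $(1,0)$ is a function on $Z$ whose value at $z$ is both
$1$ and $0$. This is a contradiction.
\end{proof}

\begin{prop}\label{p-lift}
A member of $\cC(d,p)$ which is not weakly $\delta$-exceptional has a bounded
complement.
\end{prop}
\begin{proof}
\step1 Take $t,\Delta$ as in \eqref{e-weak} with $(X,\Delta+t\bM)$ not lc over
$z$. We can assume $t<1$: if $t=1$, use $t'\Delta+(1-t')\Omega_0$ with $t'<1$
close to $1$. Let $\Omega$ be a $\Q$-complement of $(X,B+\bM)$. The pair
$(X,t\Omega+(1-t)\Gamma_0+t\bM)$ is klt with anti-ample log canonical divisor.
Replace $\Delta$ by a suitable point of the segment joining it to
$t\Omega+(1-t)\Gamma_0$. Then $\Delta\ge tB$, the pair $(X,\Delta+t\bM)$ is lc but
not klt over $z$, and $A=-(K_X+\Delta+tM_X)$ is ample.

\step2 We isolate one lc place. Let $\phi\colon W\to X$ be a high log resolution,
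and let $\Lambda_s$ be the crepant pullback for $(X,s\Delta+st\bM)$. Its
coefficients are less than $1$ for $0\le s<1$. We can assume that all components
of $\Lambda_1$ with coefficient $1$ meet the fibre over $z$. As $X$ is
$\Q$-factorial, there is a small $C\ge0$ with $\frac12\phi^*A-C$ ample, whose
support consists of these components and the exceptional divisors.

Take $s<1$ close to $1$, and scale $C$ down until the largest coefficient of
$\Lambda_s+C$ equals $1$. This value is attained only along components with
coefficient $1$ in $\Lambda_1$. After decreasing $C$ slightly, it is attained
along exactly one component $S$, and $\frac12\phi^*A-C$ is still ample. Take a
general $0\le G\sim_\Q stM_W+\frac12\phi^*A-C$ with small coefficients, and put
$\Gamma=\phi_*(\Lambda_s+C+G)$. Then $(X,\Gamma)$ is lc and $S$ is its only lc
place. Moreover $K_X+\Gamma\sim_\Q K_X+s\Delta+stM_X+\frac12A$ is anti-ample.

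\step3 If $S$ is a divisor on $X$, put $Y=X$ and $\Gamma_Y=\Gamma$. Otherwise
extract $S$ by $Y\to X$ as in \ref{ss-remarks}(4). The divisor
$-(K_Y+S)\equiv-a(S,X,0)S$ is then ample over $X$. Let $\Gamma_Y$ be the crepant
pullback of $\Gamma$, moved slightly along the segment towards $S$. In both cases
$(Y,\Gamma_Y)$ is plt, $\rddown{\Gamma_Y}=S$, and $-(K_Y+\Gamma_Y)$ is ample.

Let $B_Y$ be the transform of $B$ with the coefficient of $S$ set equal to $1$.
The pair $(X,\Delta+t\bM)$ has a $\Q$-complement by \ref{ss-remarks}(1), and its
crepant pullback to $Y$ is at least $tB_Y$. By Lemma \ref{l-round},
$(Y,B_Y+\bM)\in\cC(d,p)$. It is enough to find a bounded complement of this pair.

\step4 Make $P$ nef by an MMP $Y\bir Y'$. It does not contract $S$. Let $H'\ge0$
be a small ample divisor on $Y'$ not containing the transform of $S$, and let $H$
be its transform on $Y$. For a general $0\le G'\sim_\Q-(K_Y+\Gamma_Y+H)$, the pair
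$(Y,\Gamma_Y+H+G')$ is lc, $S$ is its only lc place, and its log canonical divisor
is $\Q$-linearly trivial. The same holds for its pushdown to $Y'$. So the pushdown
of $\Gamma_Y+G'$ satisfies the hypotheses of Proposition \ref{p-plt}.
\end{proof}

\begin{cor}\label{c-relative}
A member of $\cC(d,p)$ with $\dim Z>0$ has a bounded complement.
\end{cor}
\begin{proof}
Add to a $\Q$-complement a large multiple of the pullback of an effective
principal divisor through $z$. The result is not lc over $z$, so Proposition
\ref{p-lift} applies.
\end{proof}

\subsection{Complements from the base of a fibration}
As in \cite[Propositions 6.3, 6.5]{B19}, relative complements control the
denominators in the canonical bundle formula.

\begin{prop}\label{p-base}
Let $(X,B+\bM)\in\cC(d,p)$ with $Z$ a point and $P$ nef. Suppose there is a
contraction $f\colon X\to V$ with $0<\dim V<d$ such that $P\sim_\Q0$ and
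$M_X\sim_\Q0$ over $V$. Then $(X,B+\bM)$ has a bounded complement.
\end{prop}
\begin{proof}
\step1 Let $q$ be a multiple of $p$ which serves as the index in Corollary
\ref{c-relative}. Take a $q$-complement $B^+$ over some point of $V$. The
effective divisor $B^+-B$ is $\Q$-linearly trivial there, hence vertical. So there
is a rational function $g$ such that $K_X+B+M_X-\frac1q\Div(g)$ is vertical. Being
$\Q$-linearly trivial over $V$, this divisor is a pullback:
\begin{equation}\label{e-D}
K_X+B+M_X=f^*D+\tfrac1q\Div(g).
\end{equation}
For a prime divisor $Q$ over $V$ let $t_Q\ge0$ be the minimum of
$a(E,X,B+\bM)/\ord_EQ$ over all $E$ dominating $Q$. On each birational model
$\psi\colon V'\to V$ put
$$
B_{V'}=\sum_{Q\subset V'}(1-t_Q)Q,\qquad N_{V'}=\psi^*D-K_{V'}-B_{V'}.
$$

\step2 We show that the $N_{V'}$ define a nef b-divisor $\bN$. Flatten over $V$ a
resolution of $X$ on which $\bM$ is defined. This gives a resolution $V'\to V$, a
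normal birational model $\phi\colon W\to X$ dominating that resolution, and an
equidimensional contraction $f'\colon W\to V'$. The divisor $C=\phi^*M_X-M_W$ is
effective and anti-nef over $V'$. Any such divisor contains every fibre that it
meets. So $C$ is vertical, and its components map onto divisors. Let $C'$ be the
largest divisor with $f'^*C'\le C$. The same remark applied to $C-f'^*C'$ gives
$C=f'^*C'$.

Write $M_X\sim_\Q f^*D_0$. Then $M_W\sim_\Q f'^*(\psi^*D_0-C')$, so
$\psi^*D_0-C'$ is nef. The thresholds of the usual pair $(X,B)$ are
$t_Q+\ord_QC'$. Hence $\bN$ is the sum of the nef b-divisor defined by
$\psi^*D_0-C'$ and the one given by Theorem \ref{t-cbf} for
$K_X+B\sim_\Q f^*(D-D_0)$.

\step3 Fix $Q$. We construct a model of Fano type over its generic point. Replace
$V'$ by a higher resolution containing $Q$. Replace $W$ by a smooth model over
$V'$ on which the $\phi$-exceptional divisors and the pullbacks of $B,\Omega_0,Q$
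form an snc divisor. Then shrink $V'$ to an affine open set meeting $Q$. We can
assume that every vertical component of this snc divisor dominates $Q$, and that
$Q$, $\psi^*D$, $\psi^*D_0$ and $\bM$ are $\Q$-linearly trivial.

Let $\Gamma_W$ be the crepant pullback of the usual klt pair
$(X,(1-\delta)B+\delta\Omega_0)$. Add to it the rational multiple of $f'^*Q$ which
makes the largest coefficient along a component of $f'^*Q$ equal to $1-\delta$.
Let $S$ be a component where this value is attained. Choose $R\ge0$ whose support
consists of the horizontal $\phi$-exceptional divisors and the components of
$f'^*Q$ other than $S$, so that $\Delta=\Gamma_W+R$ has coefficients in $(0,1)$
along all of them. Then $(W,\Delta)$ is klt, $\Delta$ is big over $V'$, and
$K_W+\Delta\sim_\Q R$.

A rational function with poles only along $R$ is regular on the generic fibre of
$f$, so it comes from $V'$. It has no pole along $S$, so it is regular on $V'$.
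By \cite{BCHM}, an MMP on $K_W+\Delta$ over $V'$ ends with a model $Y$ on which
$R_Y$ is semi-ample. The description of the sections forces $R_Y=0$. Thus the MMP
contracts exactly the components of $R$. Now $(Y,\Delta_Y)$ is klt, $\Delta_Y$ is
big over $V'$, and $K_Y+\Delta_Y\sim_\Q0$. So $Y$ is of Fano type over $V'$.

\step4 We prove that
\begin{equation}\label{e-integral}
q(t_Q+\ord_QD)\in\Z.
\end{equation}
Let $B_Y$ be the sum of $S$ and the horizontal part of the transform of $B$. Then
$\Delta_Y\ge(1-\delta)B_Y$. Apply Lemma \ref{l-round} and Corollary
\ref{c-relative} over a closed point of $Q$. We get a $q$-complement $B_Y^+$ of
$(Y,B_Y+\bM)$, say $q(K_Y+B_Y^++M_Y)=\Div(g')$. On the generic fibre,
$\Div(g'/g)=q(B_Y^+-B_Y)\ge0$. So $u=g'/g$ lies in $\Bbbk(V)$. Comparing with
\eqref{e-D}, for every $E$ dominating $Q$ we obtain
$$
a(E,Y,B_Y^++\bM)=a(E,X,B+\bM)-\big(\tfrac1q\ord_Qu-\ord_QD\big)\ord_EQ.
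$$
The left side is non-negative, and it is zero for $E=S$. Therefore
$t_Q=\frac1q\ord_Qu-\ord_QD$, which proves \eqref{e-integral}.

\step5 We apply induction on $V$. By \eqref{e-integral}, $q\bN$ is b-Cartier. For
a prime divisor $Q\subset V$ choose a prime divisor $E\subset X$ dominating it,
and put $l=\ord_EQ$. By \eqref{e-D}, $qf^*D$ is integral, so $ql\ord_QD\in\Z$.
Hence $qlt_Q\in\Z$. Also $0\le lt_Q\le a(E,X,B+\bM)\le1$. Thus the coefficients of
$B_V$ lie in $\Phi_q$.

The pair $(V,B_V+\bN)$ is lc, with log discrepancies $t_Q$. The variety $V$ is of
Fano type and $-D$ is nef. So there is an $n$-complement $B_V+R_V$, with $n$
bounded and divisible by $q$. Put $B^+=B+f^*R_V$. Then $n(K_X+B^++M_X)\sim0$ by
\eqref{e-D}. If $E$ dominates some $Q$, then
$$
a(E,X,B^++\bM)\ge(t_Q-\ord_QR_V)\ord_EQ\ge0.
$$
The other log discrepancies are unchanged, so $B^+$ is an $n$-complement.
\end{proof}

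%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Boundedness of weakly exceptional pairs}

\begin{prop}\label{p-exc}
Fix $d,p,m\in\N$. Consider the $(X,B+\bM)\in\cC(d,p)$ such that
\begin{itemize}
\item $Z$ is a point and $P$ is nef,
\item the pair is weakly $\delta$-exceptional, and
\item $|-mK_X|$ defines a birational map.
\end{itemize}
Then the varieties $X$ are bounded, and the pairs have bounded complements.
\end{prop}
\begin{proof}
\step1 Let $l\in\N$ and $G\in|-lK_X|$. We show that the usual pair
$(X,\frac\delta{2l}G)$ has a complement whose index depends only on $d,p,l$.
Let $\Omega$ be a $\Q$-complement of $(X,B+\bM)$ and put $t=1-\delta$. By
hypothesis $(X,t\Omega+\frac\delta lG+t\bM)$ is lc. Average it with the klt pair
$(X,t\Omega+\delta\Gamma_0+t\bM)$, and apply \ref{ss-remarks}(3) and (1). This
gives a $\Q$-complement of $(X,\frac\delta{2l}G)$. So this pair lies in
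$\cC(d,p')$, where $p'$ is the denominator of $\frac\delta{2l}$. If
$(X,\frac1lG)$ is lc, then $\frac1lG$ is an $l$-complement. If not, then
Proposition \ref{p-lift} applies.

\step2 We construct a sub-lc boundary from a logarithmic form. By Step 1, after
replacing $m$ by a bounded multiple, $(X,0)$ has an $m$-complement. Hence
$(X,\frac1mD)$ is lc for a general $D\in|-mK_X|$. Take general members
$D_0,\dots,D_d$ and write $D_i-D_0=\Div(g_i)$. As the system is birational, the
functions $g_1,\dots,g_d$ are algebraically independent. So
$$
\omega=\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_d}{g_d}\ne0.
$$
Along any prime divisor $E$ over $X$ this form has at most a simple pole, and it
has no pole if every $\ord_Eg_i$ is zero. Put $\Theta=-\Div(\omega)$ on $X$. Then
$K_X+\Theta\sim0$ and $a(E,X,\Theta)=1+\ord_E\omega\ge0$. Moreover
$$
G:=\sum D_i-\Theta\ge0,\qquad G\sim-lK_X,\qquad l=(d+1)m-1.
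$$
Suppose $E$ is an lc place of every $(X,\frac1mD_i)$. Then
$\ord_ED_i=m\,a(E,X,0)$ for all $i$. So every $\ord_Eg_i$ is zero, and
$a(E,X,\Theta)\ge1$.

\step3 We bound $X$. Let $\Omega_1\ge\frac\delta{2l}G$ be the bounded complement
given by Step 1. Put $\eta=\frac\delta{8l}$ and
$$
C=\frac1{2(d+1)m}\sum D_i+\Big(\frac12-\eta\Big)\Omega_1+\eta\Theta.
$$
This divisor is effective, because $(\frac12-\eta)\Omega_1\ge\eta G$ and
$G+\Theta\ge0$. It is a convex combination, with positive weights, of the
$\frac1mD_i$, $\Omega_1$ and $\Theta$. These define sub-lc pairs which have no
common lc place, by Step 2. So $(X,C)$ is klt. Also $C\sim_\Q-K_X$ is big and its
coefficients have bounded denominators. By Theorem \ref{t-bnd}(3), $X$ is bounded.

\step4 We find a complement. By Lemma \ref{l-denom} there is a bounded multiple
$q$ of $p$ such that $q\phi^*P$ is Cartier on a high log resolution
$\phi\colon W\to X$ of $(X,\Gamma_0)$. The divisor
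$E=\rdup{K_W-\phi^*(K_X+\Gamma_0)}$ is effective and exceptional. By vanishing,
$$
h^0(jqP)=\chi(W,\cO_W(E+jq\phi^*P))\qquad\text{for all integers }j\ge0.
$$
The right side is a polynomial in $j$ of degree at most $d$, with value $1$ at
$j=0$. So it is non-zero for some $1\le j\le d+1$. With $n=(d+1)!\,q$ we get
$0\le R\sim nP$. The pair $(X,B+\frac1nR+\bM)$ is lc by the case $t=1$ of
\eqref{e-weak}. Hence $B+\frac1nR$ is an $n$-complement.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Proofs of main results}

Theorem \ref{t-bir} was proved in Section 4.

\begin{proof}[Proof of Theorem \ref{t-compl}]
We use induction on $d$, the case $d=0$ being trivial.

\step1 We reduce to the class $\cC(d,p)$. Replace $z$ by a closed point of its
closure, and $X$ by a small $\Q$-factorialisation. A $\Q$-complement exists by
\ref{ss-remarks}(1). By Lemma \ref{l-round}, one still exists after we raise to
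$1$ all coefficients of $B$ that exceed $1-\delta(d,p)$. Only finitely many
elements of $\Phi_p$ are at most $1-\delta(d,p)$. So after replacing $p$ by a
bounded multiple, the pair lies in $\cC(d,p)$. From now on $\delta$ refers to this
new $p$. By Corollary \ref{c-relative} we can assume that $Z$ is a point.

Suppose $P$ is nef and an MMP on $-K_X$ ends with a $\delta$-lc variety. This MMP
preserves anti-pluricanonical systems. So $|-mK_X|$ is birational for a bounded
$m$ by Theorem \ref{t-bir}, and Proposition \ref{p-lift} or Proposition
\ref{p-exc} gives a bounded complement. We refer to this situation as $(*)$.

\step2 We reduce to the case $\rddown B\ne0$. Make $P$ nef and let $\Omega$ be a
$\Q$-complement. If $(X,\Omega+\bM)$ is $\delta$-lc, then so is the outcome of any
MMP on $X$, and we are in situation $(*)$. Otherwise take $E$ with
$a(E,X,\Omega+\bM)<\delta$. Extract it if necessary, using \ref{ss-remarks}(4),
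and give it coefficient $1$ in the transform of $B$. The crepant pullback of
$\Omega$ is at least $1-\delta$ times the new boundary. So the new pair lies in
$\cC(d,p)$ by Lemma \ref{l-round}, and its complements push down to complements of
the old pair. Making $P$ nef again, we can assume that $P$ is nef and
$\rddown B\ne0$.

\step3 We reduce to the case $P\sim_\Q0$ and $\bM\sim_\Q0$. Let $X\to V_0$ be the
contraction defined by $P$. Suppose $M_X$ is big over $V_0$. Then $M_X+jP$ is big
for large $j$. Since $M_X$ and $P$ are pseudo-effective, $P+\delta M_X$ is big
too. Choose $0\le D\sim_\Q P+\delta M_X$ containing a component of $\rddown B$.
Taking $\Delta=B+D$ and $t=1-\delta$ in \eqref{e-weak}, we see that the pair is
not weakly $\delta$-exceptional. So Proposition \ref{p-lift} applies.

Suppose $M_X$ is not big over $V_0$. Run an MMP on $M_X$ over $V_0$, which is
$P$-trivial. We can then assume that $M_X$ is semi-ample over $V_0$. It defines a
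contraction $X\to V$ over $V_0$ with $\dim V<d$. If $\dim V>0$, apply Proposition
\ref{p-base}. Otherwise $P\sim_\Q0$ and $M_X\sim_\Q0$. The effective divisor
$\phi^*M_X-M_W$ is then anti-nef, hence zero. So $\bM\sim_\Q0$.

\step4 We treat the remaining case. As $X$ is klt, only finitely many divisors
over $X$ have $a(E,X,0)<\delta$. Extract them by $Y\to X$ as in
\ref{ss-remarks}(4). Then $Y$ is $\delta$-lc. Let $\Omega_Y$ be the crepant
pullback of $B$, and let $B_Y$ be the transform of $B$ plus the reduced
exceptional divisor. We have $(1-\delta)B_Y\le\Omega_Y\le B_Y$. By Lemma
\ref{l-round}, $(Y,B_Y+\bM)$ has a $\Q$-complement. Since $K_Y+\Omega_Y\sim_\Q0$,
this forces $B_Y=\Omega_Y$. So we can replace $(X,B)$ by $(Y,B_Y)$.

Finally run an MMP on $K_X$. It is $P$-trivial and keeps $X$ $\delta$-lc. Since
$-K_X$ is big, it ends with a Mori fibre space $X\to V$. If $\dim V>0$, apply
Proposition \ref{p-base}. If $V$ is a point, then $X$ is a $\delta$-lc Fano
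variety and we are in situation $(*)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-nonvan}]
Apply Theorem \ref{t-compl} with $Z$ a point, $B=0$ and $\bM=0$, and take $m=n$
and $M=nB^+$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
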